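\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathsf d}
\newcommand{\one}{\mathbf 1}
\newcommand{\nd}{\nabla_{\!\delta}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}

\begin{document}

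\title[From NLS to free boundary Euler equations]{Semi-classical limit without hyperbolicity or analyticity: from nonlinear Schr\"odinger equations to free boundary Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the semi-classical limit of Schr\"odinger equations which are focusing at low density and defocusing at high density, such as the cubic-quintic equation. The associated Euler system changes type. We justify hydrodynamic limits in which the elliptic region is confined to a moving interface. In the usual scaling, the limit is a compressible liquid with a free boundary. On a longer time scale, it is an incompressible liquid with surface tension: every smooth motion of a drop without cavities, with or without vorticity, is obtained for as long as it stays smooth. The wave functions only have finite energy, and convergence is assumed at the initial time only.
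\end{abstract}
\maketitle

\section{Introduction}

\subsection{Setting}

We study the limit $\eps\to0$ in
\begin{equation}\label{eq:nls}
i\eps\partial_tu^\eps+\frac{\eps^2}{2}\Delta u^\eps=Vu^\eps+\frac1\delta f(|u^\eps|^2)u^\eps,\qquad (t,x)\in[0,T]\times\R^n,
\end{equation}
where $n\ge2$, and either $\delta=1$ or $\delta=\eps^2$. The potential $V=V(x)$ is real, smooth, and bounded with all its derivatives. Let $F(\rho)=\int_0^\rho f$. We assume throughout that $r\mapsto f(r^2)$ is real and smooth on $[0,\infty)$, and that
\begin{equation}\label{eq:hyp}
\begin{aligned}
&f(0)>0,\qquad F>0\text{ on }(0,1),\qquad F(1)=f(1)=0,\\
&f'>0\text{ on }[1,\infty),\qquad f(+\infty)=+\infty,\qquad \rho f(\rho)\le CF(\rho)\text{ for }\rho\ge2.
\end{aligned}
\end{equation}
A constant in $f$ only multiplies $u^\eps$ by a time dependent phase. Up to such a constant and to scaling, the focusing cubic, defocusing quintic nonlinearity is
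\[
f(\rho)=\tfrac12-2\rho+\tfrac32\rho^2,\qquad F(\rho)=\tfrac12\rho(1-\rho)^2,
\]
and it satisfies \eqref{eq:hyp}. It is used for superfluid droplets \cite{JR} and for ``liquid light'' \cite{Mi}. Another example is $f(\rho)=\frac12-3\rho+\frac52\rho^{3/2}$, the model of quantum droplets \cite{Pe}.

The choice $\delta=1$ is the usual semi-classical scaling. Both choices describe solutions of large mass to a single equation: when $V=0$, we have $u^\eps(t,x)=\Psi\big(t/(\eps\delta),x/(\eps\sqrt\delta)\big)$, with
\[
i\partial_t\Psi+\tfrac12\Delta\Psi=f(|\Psi|^2)\Psi .
\]
If $\Psi$ occupies a region of large diameter $l$, then $\delta=1$ corresponds to times of order $l$, and $\delta=\eps^2$ to times of order $l^{3/2}$.

\subsection{Formal limit: a liquid with a free boundary}

The position and momentum densities $\rho^\eps=|u^\eps|^2$ and $J^\eps=\eps\IM(\bar u^\eps\nabla u^\eps)$ satisfy
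\begin{equation}\label{eq:cons}
\left\{\begin{aligned}
&\partial_t\rho^\eps+\dv J^\eps=0,\\
&\partial_tJ^\eps+\eps^2\dv\RE(\nabla u^\eps\otimes\nabla\bar u^\eps)+\nabla\Big(\frac{p(\rho^\eps)}{\delta}-\frac{\eps^2}{4}\Delta\rho^\eps\Big)+\rho^\eps\nabla V=0,
\end{aligned}\right.
\end{equation}
where $p(\rho)=\rho f(\rho)-F(\rho)$. The conserved energy is
\[
E^\eps=\int_{\R^n}\Big(\frac{\eps^2}{2}|\nabla u^\eps|^2+\frac1\delta F(\rho^\eps)+V\rho^\eps\Big)dx .
\]
For $\delta=1$, WKB analysis leads to the compressible Euler system with pressure $p$. This system fails to be hyperbolic where $f'<0$, and \eqref{eq:hyp} forces $f'$ to be negative somewhere in $(0,1)$.

The density may however cross this range inside a thin layer. Set
\[
q(r)=\sqrt{2F(r^2)}\ \text{ for }0\le r\le1,\qquad q(r)=0\ \text{ for }r\ge1,\qquad \sigma=\int_0^1q(r)\,dr .
\]
The function $q$ is smooth on $[0,1]$, where it is comparable to $r(1-r)$. The solution to
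\begin{equation}\label{eq:R}
R'=q(R),\qquad R(0)=\tfrac12,
\end{equation}
increases from $0$ to $1$ and converges exponentially at both ends. For $V=0$, the function $R(x_1/(\eps\sqrt\delta))$ is a stationary solution to \eqref{eq:nls}. It joins the vacuum to a liquid of density one, and its energy per unit area is $\sigma\eps/\sqrt\delta$.

One thus expects the mass to fill a moving domain $\Omega_t$, with boundary $\Gamma_t$. Let $s(t,x)$ be the signed distance to $\Gamma_t$, positive in $\Omega_t$. For $\delta=1$ the surface energy is negligible, and the expected limit is
\begin{equation}\label{eq:comp}
\left\{\begin{aligned}
&\partial_t\bar\rho+\dv(\bar\rho v)=0,\quad \partial_tv+v\cdot\nabla v+\nabla f(\bar\rho)+\nabla V=0&&\text{in }\Omega_t,\\
&\bar\rho=1,\quad \partial_ts+v\cdot\nabla s=0&&\text{on }\Gamma_t .
\end{aligned}\right.
\end{equation}
For $\delta=\eps^2$ the liquid becomes incompressible and the surface energy survives. The expected limit is the Euler system with surface tension, that is, the system of capillary water waves:
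\begin{equation}\label{eq:cap}
\left\{\begin{aligned}
&\dv v=0,\quad \partial_tv+v\cdot\nabla v+\nabla P+\nabla V=0&&\text{in }\Omega_t,\\
&P=-\sigma\Delta s,\quad \partial_ts+v\cdot\nabla s=0&&\text{on }\Gamma_t .
\end{aligned}\right.
\end{equation}
Here $-\Delta s$ is the sum of the principal curvatures of $\Gamma_t$. For the local existence of smooth solutions, we refer to \cite{Li} for the compressible liquid, and to \cite{CS,SZ} for the capillary one.

\subsection{Rigorous limit: earlier work and framework}

For $\delta=1$ and $f'>0$, the semi-classical limit was justified in Sobolev spaces by Grenier \cite{Gr}. Degenerate hyperbolic cases are treated in \cite{AC1,CR}. Lin and Zhang \cite{LZ} obtained the convergence of the densities by the modulated energy method, which goes back to Brenier \cite{Br}.

Without hyperbolicity, WKB analysis has been justified for analytic data and short times: see G\'erard \cite{Ge}, Thomann \cite{Th}, and Carles and Gallo \cite{CG1,CG2}. The paper \cite{CG1}, which allows polynomial nonlinearities of any sign as well as a derivative term, is our starting point. By a theorem of M\'etivier \cite{Me}, analyticity is essentially necessary for solving the limit system in the elliptic region. For the cubic-quintic equation, this obstruction is discussed in \cite[Section~7]{AC2}. We ask which limit can be justified for such equations when analyticity is dropped as well.

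The static side of the liquid picture is well understood. The convergence of the energy to the perimeter is the Modica--Mortola theorem \cite{Mo}, and large ground states look like balls of liquid \cite{KOPV,LR}. Concerning the dynamics, interface conditions for Korteweg fluids were derived by asymptotic expansions in \cite{HKK}. Rigorous sharp interface limits for fluids with surface tension are known for dissipative models, such as the Navier--Stokes/Allen--Cahn system \cite{AFM}. Dissipation plays a real role there: when the mobility is too small, the flow deforms the transition layer, and the limit may violate Laplace's law \cite{AL}. For conservative equations, Jerrard \cite{Je} derived timelike minimal surfaces from semilinear wave equations, a problem with no flow in the bulk. To our knowledge, neither \eqref{eq:comp} nor \eqref{eq:cap} has been derived from a Schr\"odinger equation.

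We call \emph{finite energy solution} a solution $u^\eps\in C([0,T];H^1(\R^n))$ to \eqref{eq:nls} whose energy is finite and constant, and which satisfies \eqref{eq:cons} in the sense of distributions. For the two examples above and $n\in\{2,3\}$, every datum in $H^1$ generates a global solution of this kind. See \cite{Ca}, and \cite{Zh} for the cubic-quintic equation in dimension three (with $V=0$). The identities \eqref{eq:cons} follow by approximation with $H^2$ data.

By a \emph{smooth solution} to \eqref{eq:comp} or \eqref{eq:cap} on $[0,T]$, we mean that $\Omega_0$ is a nonempty smooth bounded open set, that the unknowns are restrictions of smooth compactly supported functions on $[0,T]\times\R^n$, and that $\Omega_t$ is the image of $\Omega_0$ by the flow of $v$. We set $\bar\rho=0$ outside $\Omega_t$, and $\bar\rho=\one_{\Omega_t}$ in the case of \eqref{eq:cap}. The initial energies of \eqref{eq:comp} and \eqref{eq:cap} are, respectively,
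\[
E_0=\int_{\Omega_0}\Big(\frac12\bar\rho|v|^2+F(\bar\rho)+V\bar\rho\Big)\Big|_{t=0},\qquad
E_0=\int_{\Omega_0}\Big(\frac12|v|^2+V\Big)\Big|_{t=0}+\sigma|\Gamma_0| .
\]
In both cases, the initial error is
\[
\iota^\eps=\|\rho^\eps(0)-\bar\rho(0)\|_{L^1}+\|J^\eps(0)-\bar\rho v(0)\|_{L^1}+|E^\eps-E_0| .
\]

\subsection{Main results}

We begin with the usual scaling.

\begin{theorem}\label{th:comp}
Let $\delta=1$. Let $(\Omega_t,\bar\rho,v)$ be a smooth solution to \eqref{eq:comp} on $[0,T]$, with positive pressure and satisfying the Taylor sign condition:
\begin{equation}\label{eq:taylor}
\bar\rho>1\ \text{ in }\Omega_t,\qquad \nabla s\cdot\nabla\bar\rho>0\ \text{ on }\Gamma_t,\qquad 0\le t\le T.
\end{equation}
There exists $C$ such that for all $\eps\in(0,1]$, every finite energy solution to \eqref{eq:nls} with $\iota^\eps\le1$ satisfies
\[
\sup_{0\le t\le T}\big(\|\rho^\eps-\bar\rho\|_{L^1}+\|J^\eps-\bar\rho v\|_{L^1}\big)\le C(\iota^\eps+\eps^2)^{1/2}.
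\]
\end{theorem}

The main result of the paper is the derivation of \eqref{eq:cap}. It requires no sign condition on the pressure, no smallness, and no assumption on the vorticity.

\begin{theorem}\label{th:cap}
Let $\delta=\eps^2$. Let $(\Omega_t,v,P)$ be a smooth solution to \eqref{eq:cap} on $[0,T]$, such that $\R^n\setminus\overline{\Omega_0}$ is connected. There exist $C,\beta>0$ such that for all $\eps\in(0,1]$, every finite energy solution to \eqref{eq:nls} with $\iota^\eps\le1$ satisfies
\[
\sup_{0\le t\le T}\big(\|\rho^\eps-\one_{\Omega_t}\|_{L^1}+\|J^\eps-v\one_{\Omega_t}\|_{L^1}\big)\le C(\iota^\eps+\eps)^\beta .
\]
\end{theorem}

The kinetic and surface energies also converge separately, so no energy is lost to sound or to small droplets.

\begin{corollary}\label{cor:energy}
In the setting of Theorem~\ref{th:cap}, assume that $\iota^\eps\to0$. Then, uniformly on $[0,T]$, we have $J^\eps/|u^\eps|\to v\one_{\Omega_t}$ in $L^2(\R^n)$, and
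\[
\int_{\R^n}\varphi\Big(\frac{\eps^2}{2}\big|\nabla|u^\eps|\big|^2+\frac{1}{\eps^2}F(\rho^\eps)\Big)\longrightarrow\sigma\int_{\Gamma_t}\varphi\qquad\text{for all bounded }\varphi\in C^1(\R^n).
\]
\end{corollary}

Here and below, $J^\eps/|u^\eps|=0$ where $u^\eps=0$. Finally, every initial state of the liquid can be approximated.

\begin{proposition}\label{prop:data}
In the setting of either theorem, there are data $u_0^\eps\in H^1(\R^n)$ with $\iota^\eps=O(\eps^{1/3})$. If $v(0)=\nabla\phi_0$ in $\Omega_0$, one can take WKB data $u_0^\eps=a_0^\eps e^{i\phi_0/\eps}$, with $\iota^\eps=O(\eps)$.
\end{proposition}

These statements concern quadratic observables, and not the phase of $u^\eps$. They do not include the derivative term of \cite{CG1}, nor limit densities which lie in the elliptic range on an open set. The exponent $\beta$ given by the proof decays exponentially with $T$.

The proof of Theorem~\ref{th:cap} starts from the sum of the modulated energy of \cite{LZ} and of the relative interface energy of Fischer, Laux and Simon \cite{FLS}; the latter originates in \cite{JS,FH}. Two difficulties come from the absence of dissipation.

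First, the flow stretches the transition layer. In the evolution of the modulated energy, this produces a term which is only bounded by its square root (Section~\ref{sec:energy}). We cancel this term in Section~\ref{sec:corr} by correcting the velocity at the scale of the layer. The position of the layer is not known at that scale, so the corrector is a nonlinear function of the unknown $\rho^\eps$. This is the main new ingredient.

Second, without the Taylor sign condition the natural functional is not coercive. In Section~\ref{sec:conv} we show that the defect of coercivity is controlled by a weak norm of $\rho^\eps-\one_{\Omega_t}$, which is propagated by the conservation of mass.

\section{Modulated conservation laws and the compressible limit}

From now on we omit the superscript $\eps$, and we assume $\iota\le1$. The constants $c,C>0$ depend only on $n,f,V,T$ and the smooth solution, and $a\approx b$ means $cb\le a\le Cb$. Unless specified otherwise, integrals are over $\R^n$.

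Let $\dd=\min(|s|,1)$ and $D=\partial_t+v\cdot\nabla$, where $v$ is extended to a smooth compactly supported field. The derivative $D$ is tangent to the moving boundary. Hence, if $\varphi$ is smooth, bounded with its derivatives, and vanishes on $\Gamma_t$ for all $t$, then
\begin{equation}\label{eq:vanish}
|\varphi|+|D\varphi|\le C\dd .
\end{equation}
The set $\{\dd<\tau\}$ has measure $O(\tau)$ for $\tau\le1$. Optimizing in $\tau$, we get
\begin{equation}\label{eq:layer}
\int G\le C\Big(\int G\dd\Big)^{1/2}+\int G\dd\qquad\text{whenever }0\le G\le C.
\end{equation}

Set $r=|u|$, $\Lambda=J/r$ and $w=\Lambda-rv$. Since $\nabla u=0$ almost everywhere on $\{u=0\}$, we have
\[
\eps^2\RE(\nabla u\otimes\nabla\bar u)=\eps^2\nabla r\otimes\nabla r+\Lambda\otimes\Lambda,\qquad J=\rho v+rw .
\]
Define
\begin{align}
\cK&=\int\Big(\frac12|w|^2+\frac{\eps^2}{2}|\nabla r|^2+\frac{F(\rho)}{\delta}\Big)=E-\int J\cdot v+\int\rho\Big(\frac{|v|^2}{2}-V\Big),\label{eq:K}\\
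\cS(X)&=\int\Big(\eps^2\nabla r\otimes\nabla r:\nabla X+\frac{p(\rho)}{\delta}\dv X+\frac{\eps^2}{4}\nabla\rho\cdot\nabla\dv X\Big).\notag
\end{align}
By conservation of mass and energy, $\|\rho\|_{L^1}+\cK\le C$. Note also that $p$ is locally Lipschitz and that $|p(\rho)|\le C(F(\rho)+\rho)$.

\begin{lemma}\label{lem:tool}
Let $\varphi$ be bounded and Lipschitz on $[0,T]\times\R^n$. Let $X\in C^1([0,T];C^2(\R^n))$ be a compactly supported vector field. Then
\begin{align}
\frac{d}{dt}\int\rho\varphi&=\int\big(\rho D\varphi+rw\cdot\nabla\varphi\big),\label{eq:mass}\\
\frac{d}{dt}\int rw\cdot X&=\cS(X)+\int\big(rw\cdot DX+w\otimes w:\nabla X\big)\label{eq:mom}\\
&\quad-\int\big(r(w\cdot\nabla)v+\rho(Dv+\nabla V)\big)\cdot X,\notag\\
\frac{d\cK}{dt}&=-\cS(v)-\int\big(rw\cdot(Dv+\nabla V)+w\otimes w:\nabla v\big).\label{eq:dK}
\end{align}
\end{lemma}

\begin{proof}
We have $\rho,J\in C([0,T];L^1)$, and the first equation in \eqref{eq:cons} gives \eqref{eq:mass}. The second one gives
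\[
\frac{d}{dt}\int J\cdot X=\cS(X)+\int\big(J\cdot\partial_tX+\Lambda\otimes\Lambda:\nabla X-\rho\nabla V\cdot X\big).
\]
Subtract \eqref{eq:mass} with $\varphi=v\cdot X$ and insert $\Lambda=rv+w$ to get \eqref{eq:mom}. For \eqref{eq:dK}, use the second expression in \eqref{eq:K}, with $X=v$ and $\varphi=|v|^2/2-V$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:comp}]
By \eqref{eq:taylor}, the function $f(\bar\rho)$ on $\Omega_t$ has a smooth extension $h$ which is negative outside $\overline{\Omega_t}$, equals $-1$ outside a ball, and satisfies $|h|\approx\dd$. Set
\[
\Pi=F(\rho)-h\rho+p(\bar\rho),\qquad \cE_1=\int\Big(\frac12|w|^2+\frac{\eps^2}{2}|\nabla r|^2+\Pi\Big).
\]
In $\Omega_t$ we have $\Pi=F(\rho)-F(\bar\rho)-f(\bar\rho)(\rho-\bar\rho)$. Outside, $\Pi=F(\rho)+|h|\rho$. For a large constant $\rho_*$, we claim that:
\begin{itemize}
\item[(a)] if $\rho\ge\rho_*$, then $\Pi\ge c(F(\rho)+\rho)$;
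\item[(b)] if $x\in\Omega_t$ and $1\le\rho\le\rho_*$, then $\Pi\ge c(\rho-\bar\rho)^2$;
\item[(c)] in all other cases, $\Pi\ge c\,\dd\,|\rho-\bar\rho|$.
\end{itemize}
Indeed, (a) holds because $F(\rho)/\rho\to\infty$, and (b) because $f'>0$ on $[1,\infty)$. Case (c) is clear outside $\Omega_t$. For $x\in\Omega_t$ and $\rho\le1$, we use (b) at $\rho=1$:
\[
\Pi=F(\rho)+h(1-\rho)+\Pi|_{\rho=1}\ge h(1-\rho)+c(\bar\rho-1)^2\ge ch(\bar\rho-\rho).
\]

Since $\frac{d}{dt}\int p(\bar\rho)=\int(\bar\rho Dh+p(\bar\rho)\dv v)$, Lemma~\ref{lem:tool} yields
\[
\frac{d\cE_1}{dt}=-\int\Big(rw\cdot\cR+(w\otimes w+\eps^2\nabla r\otimes\nabla r):\nabla v-\frac{\eps^2}{4}\rho\,\Delta\dv v+\cI\Big),
\]
where
\[
\cR=Dv+\nabla V+\nabla h,\qquad \cI=\big(p(\rho)-p(\bar\rho)\big)\dv v+(\rho-\bar\rho)Dh .
\]
The field $\cR$ vanishes in $\Omega_t$ and is $O(\dd)$, so $\rho|\cR|^2\le C\Pi$.

We also have $|\cI|\le C\Pi$. In case (a), this follows from the bound on $p$. In case (b), it follows from Taylor's formula, because $Dh=-p'(\bar\rho)\dv v$ in $\Omega_t$. The same identity shows that $\dv v$ vanishes on $\Gamma_t$, as $Dh$ does. Hence $|\cI|\le C\dd|\rho-\bar\rho|$ in case (c).

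Gronwall's lemma now gives $\cE_1(t)\le C(\cE_1(0)+\eps^2)$. By \eqref{eq:K}, $\cE_1(0)$ is an affine function of $(E,\rho(0),J(0))$ which vanishes at $(E_0,\bar\rho(0),\bar\rho v(0))$, so $\cE_1(0)\le C\iota$. Finally, (a), (b), (c) and \eqref{eq:layer} give $\|\rho-\bar\rho\|_{L^1}\le C\cE_1^{1/2}$. The same bound follows for $J-\bar\rho v=rw+(\rho-\bar\rho)v$.
\end{proof}

\section{The modulated energy with surface tension}\label{sec:energy}

In Sections~\ref{sec:energy} to \ref{sec:conv}, we work under the assumptions of Theorem~\ref{th:cap}. In particular, $\delta=\eps^2$. The quantity to be estimated is bounded, so we may assume that $\iota+\eps$ is small. Then $u\ne0$. We write $\chi=\one_{\Omega_t}$, and $q,F,p$ stand for $q(r),F(\rho),p(\rho)$.

We choose the extension of $v$ so that
\[
\dv v=0\quad\text{in }\R^n .
\]
To do so, start from any extension, supported in a large ball $\cB$. Its divergence vanishes in $\Omega_t$ and has mean zero on the connected set $\cB\setminus\overline{\Omega_t}$. It is therefore the divergence of a smooth field supported in the closure of that set, given by Bogovskii's operator \cite[Section~III.3]{Ga}, and we subtract this field. Smoothness in time is obtained by pulling back to $t=0$ with the flow and the Piola transform. This is the only use of the connectedness assumption.

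Fix $s_0\in(0,1/2)$ such that $s$ is smooth on $\{|s|<2s_0\}\subset\cB$. Let $\theta\in C_c^\infty((-2s_0,2s_0))$ satisfy $0\le\theta(z)\le1-z^2$ on that interval, with $\theta(z)=1-z^2$ for $|z|\le s_0$. Set
\[
\xi=\theta(s)\nabla s,\qquad\text{so that}\quad 1-|\xi|^2\approx\dd^2 .
\]
Introduce
\[
b=\frac q\eps,\qquad e=\eps\nabla r-b\,\xi,\qquad \zeta=\frac1\sigma\int_0^{r}q(r')\,dr'\in[0,1].
\]
The field $e$ measures how far $r$ is from solving \eqref{eq:R} in the direction $\xi$, and $\zeta$ is an approximate indicator function of the liquid. We have
\begin{equation}\label{eq:grad}
\delta\nabla r=q\xi+\eps e,\qquad \sigma\nabla\zeta=b^2\xi+be .
\end{equation}
The two error functionals are
\[
\cE=\cK+\sigma\int\zeta\dv\xi,\qquad \cD=\int|\zeta-\chi|\,\dd .
\]
They are bounded and continuous in time. Integrating by parts and completing the square, we find
\begin{equation}\label{eq:coerc}
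\begin{aligned}
\cE&=\frac12\int\Big(|w|^2+|e|^2+b^2(1-|\xi|^2)+\frac{2F}{\delta}\one_{r\ge1}\Big)\\
&\approx\int\Big(|w|^2+|e|^2+b^2\dd^2+\frac F\delta\one_{r\ge1}\Big).
\end{aligned}
\end{equation}

By \eqref{eq:hyp}, we have $F\approx r^2$ for $r\le\frac12$, $F\approx(1-r)^2$ for $\frac12\le r\le2$, and $F\ge cr^2$ for $r\ge2$. Therefore
\begin{equation}\label{eq:point}
|\zeta-\rho|\le Cr\sqrt F,\qquad \zeta(1-\zeta)+(r-1)_+^2\le CF,\qquad |p|\le C(r\sqrt F+F).
\end{equation}
Since $\cK\le C$, we have $\int F\le C\eps^2$. Using also \eqref{eq:layer}, we deduce
\begin{equation}\label{eq:apriori}
\begin{gathered}
\|b\|_{L^2}\le C,\qquad \|\zeta-\rho\|_{L^1}+\|p\|_{L^1}\le C\eps,\\
\int\zeta(1-\zeta)\le C\eps^2,\qquad \|\rho-\chi\|_{L^1}\le C(\sqrt{\cD}+\eps).
\end{gathered}
\end{equation}

The time derivative of $\zeta$ is singular, so we do not differentiate $\cE$. We use instead a functional which is affine in $(\rho,J)$. By the boundary condition in \eqref{eq:cap}, the function $Q=P+\sigma\dv\xi$ vanishes on $\Gamma_t$. Set
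\[
\cH=\cK-\int\rho P+\int\chi Q .
\]
Let $S$ be the symmetric part of $\nabla v$, and let $\alpha=S\xi\cdot\xi$ be the rate of normal stretching.

\begin{lemma}\label{lem:H}
We have $|\cH-\cE|\le C(\cD+\eps)$, and
\[
\Big|\frac{d\cH}{dt}+\int\alpha\,b\,\xi\cdot e\Big|\le C(\cE+\cD+\eps).
\]
\end{lemma}

\begin{proof}
Since $\cH=\cK+\sigma\int\rho\dv\xi-\int(\rho-\chi)Q$, the first claim follows from \eqref{eq:vanish} and \eqref{eq:apriori}. Next, let $\cR=Dv+\nabla V+\nabla P$. By Lemma~\ref{lem:tool},
\[
\frac{d\cH}{dt}=-\cS(v)+\sigma\int\rho\,D\dv\xi-\int\big(rw\cdot\cR+w\otimes w:\nabla v+(\rho-\chi)DQ\big).
\]
As $|\cR|\le C(1-\chi)\dd$ and $|DQ|\le C\dd$, the last integral is $O(\cE+\cD+\eps)$. In the first integral we replace $\rho$ by $\zeta$, at the cost of $O(\eps)$.

Because $\dv v=0$, we have $D\dv\xi=\dv\Xi$ with $\Xi=D\xi-(\xi\cdot\nabla)v$, and $\cS(v)$ reduces to its first term. By \eqref{eq:grad},
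\[
-\cS(v)+\sigma\int\zeta\dv\Xi=-\int\Big(b^2(S\xi+\Xi)\cdot\xi+b\,e\cdot(2S\xi+\Xi)+Se\cdot e\Big).
\]
The first coefficient is $(S\xi+\Xi)\cdot\xi=\xi\cdot D\xi=\theta(s)\theta'(s)Ds=O(\dd^2)$. The $i$-th component of the second one is $D\xi_i+\sum_j\xi_j\partial_iv_j$, which equals $\partial_i(Ds)$ on $\Gamma_t$. Since $Ds=0$ on $\Gamma_t$, this vector is normal to $\Gamma_t$, and its scalar product with $\xi$ is $\alpha$. Thus $2S\xi+\Xi=\alpha\xi+O(\dd)$, and we conclude with \eqref{eq:coerc}.
\end{proof}

\section{The corrector}\label{sec:corr}

The term $\int\alpha b\,\xi\cdot e$ is only $O(\sqrt{\cE})$. We show that, up to acceptable errors, it is the time derivative of a small quantity. In this section,
\[
\eps\le\lambda\le\tfrac12,\qquad K=\log(1/\lambda),
\]
and the constants do not depend on $\lambda$.

\begin{proposition}\label{prop:corr}
There is an absolutely continuous function $\cC$ on $[0,T]$ such that
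\[
|\cC|\le C\eps,\qquad \Big|\frac{d\cC}{dt}+\int\alpha\,b\,\xi\cdot e\Big|\le CK(\cE+\lambda).
\]
\end{proposition}

We shall take $\cC=\int rw\cdot X$, with $X=\delta\,\omega\,\alpha\xi$. The scalar $\omega$ is a fixed profile, evaluated at a function $Z$ which plays the role of the distance to the layer of $u$, in units of $\delta$.

\subsection{The profile}

With $R$ given by \eqref{eq:R}, define
\[
k=\frac{R'}{R},\qquad I(z)=\frac{1}{R(z)^2}\int_{-\infty}^zR^2,\qquad \gamma=-2kI .
\]
Then $I'=1+\gamma$ and $k'=(q'(R)-k)k$. This gives
\begin{equation}\label{eq:ode}
R\gamma'+\big(3q(R)-Rq'(R)\big)\gamma=-2q(R).
\end{equation}
The functions $k,k',k''$ are $O(1-R)$, and $I\le C(1+z_+)$. Hence
\begin{equation}\label{eq:mu}
|\gamma|+|\gamma'|+|\gamma''|\le C\mu,\qquad\text{where }\mu(z)=(1+z_+)(1-R(z))\le C.
\end{equation}
Let $L$ be the Lipschitz constant of $q$. Both $\log R$ and $\log(1-R)$ are $L$-Lipschitz. In particular, $\mu(z')\le C\mu(z)$ for $|z'-z|\le1$.

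\subsection{Locating the layer}

Let $\eta(y)=c\exp\big(-(2L+1)\sqrt{1+|y|^2}\big)$, normalized by $\int\eta=1$. Set
\[
M\varphi(x)=\int\eta(y)\varphi(x+\delta y)\,dy,\qquad \nd=\delta\nabla .
\]
Since $|\nabla^j\eta|\le C_j\eta$, we have $|\nd^jM\varphi|\le C_jM|\varphi|$. We introduce
\[
a_1=M\rho>0,\qquad a_2=M\big((1-a_1)_+^2\big),\qquad \ell=\log\frac{a_1+\lambda^2}{(1+a_1)(a_2+\lambda^2)} .
\]
The size of $a_1$ locates the layer from the vacuum side, and that of $a_2$ from the liquid side. For the planar profile and $\lambda=0$, these three functions become
\begin{gather*}
A_1(z)=\int\eta(y)R(z+y_1)^2dy,\qquad A_2(z)=\int\eta(y)\big(1-A_1(z+y_1)\big)^2dy,\\
\ell_0=\log\frac{A_1}{(1+A_1)A_2}.
\end{gather*}
The Lipschitz bounds on $\log R$ and $\log(1-R)$ give
\begin{equation}\label{eq:A}
A_1\approx R^2,\qquad 1-A_1\approx1-R,\qquad A_2\approx(1-R)^2,
\end{equation}
as well as $A_1'\ge cR^2(1-R)$ and $-A_2'\ge cR^2(1-R)^2$. Thus $\ell_0'\ge c(1-R)+cR^2\ge c$. Moreover, $|A_i^{(j)}|\le C_jA_i$. So $\ell_0$ is a diffeomorphism of $\R$, and all derivatives of positive order of $\ell_0$ and $\ell_0^{-1}$ are bounded. We define
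\[
Z=\ell_0^{-1}(\ell),\qquad \omega=\int_0^Z\gamma(z)\,dz .
\]
By conservation of mass, $a_1$, $a_2$ and $\omega$ are $C^1$ in time with values in smooth functions of $x$.

We have $|\ell|\le CK$ and $|\nd\ell|+|\nd^2\ell|\le C$. Therefore
\begin{equation}\label{eq:omega}
|Z|+|\omega|\le CK,\qquad |\nd\omega|+|\nd^2\omega|\le C\mu(Z)\big(|\nd\ell|+|\nd^2\ell|\big)\le C .
\end{equation}
Since $(1-R)^2\le CA_2\le Ce^{-\ell_0}$, we also have
\begin{equation}\label{eq:muZ}
\mu(Z)^2\le CK^2e^{-\ell}\le CK^2(a_2+\lambda^2)\Big(1+\frac1{a_1}\Big).
\end{equation}

The next lemma says that $\omega$ nearly solves a multidimensional version of \eqref{eq:ode}. With the convention $q'(r)=0$ for $r\ge1$, set
\[
\cL=\tfrac12(q-rq')(\xi\cdot\nd\omega)\,\xi+q|\xi|^2\nd\omega+\tfrac12r(\nd^2\omega)\xi .
\]

\begin{lemma}\label{lem:space}At each time, there is a function $N\ge q\dd$ with $\delta^{-1}\int N^2\le C(\cE+\lambda)$ such that, almost everywhere,
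\[
r|\nd\omega|\le CK(q+N),\qquad \big|\cL+q|\xi|^2\xi\big|\le CKN .
\]
\end{lemma}

\begin{proof}
\textbf{First step: comparison with a planar profile.}
Given $x$, let $\nu=\xi(x)/|\xi(x)|$, or a fixed unit vector if $\xi(x)=0$. If $0<r(x)<1$, write $r(x)=R(z)$ and set $\tilde r(y)=R(z+\nu\cdot y)$. Otherwise, set $\tilde r(y)=r(x)$. In all cases, $\tilde r(0)=r(x)$ and $\nabla\tilde r=q(\tilde r)\nu$.

For $x'=x+\tau\delta y$ with $0\le\tau\le1$, we have $|\xi(x')-\nu|\le C(\dd(x')+\delta|y|)$. By \eqref{eq:grad}, for almost all $(x,y)$,
\[
\Big|\frac{d}{d\tau}r(x')-q(r(x'))\,\nu\cdot y\Big|\le C(1+|y|)^2N_0(x'),\qquad N_0=\eps|e|+q\dd+\delta q .
\]
Gronwall's lemma gives
\[
|r(x+\delta y)-\tilde r(y)|\le C(1+|y|)^2e^{L|y|}\int_0^1N_0(x+\tau\delta y)\,d\tau .
\]
Define
\[
B(x)^2=\int(\eta+\eta*\eta)(y)\,|r(x+\delta y)-\tilde r(y)|^2dy .
\]
By the decay of $\eta$ and \eqref{eq:coerc}, $\int B^2\le C\int N_0^2\le C\delta(\cE+\delta^2)$.

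Let $\tilde a_1=\eta*\tilde r^2$ and $\tilde a_2=\eta*(1-\tilde a_1)_+^2$. If $0<r(x)<1$, then $\tilde a_i(y)=A_i(z+\nu\cdot y)$. If $r(x)\ge1$, then $\tilde a_1$ is constant and $\tilde a_2=0$. By Minkowski's inequality,
\[
\Big|\sqrt{a_1(x+\delta y)}-\sqrt{\tilde a_1(y)}\Big|^2\le\int\eta(y')\,\big|r(x+\delta(y+y'))-\tilde r(y+y')\big|^2dy' .
\]
The map $\tau\mapsto(1-\tau^2)_+$ is $2$-Lipschitz. Hence $(1-a_1(x+\delta\,\cdot))_+$ and $(1-\tilde a_1)_+$ are at distance at most $2B(x)$ in $L^2(\eta\,dy)$. The same is true of $r(x+\delta\,\cdot)$ and $\tilde r$. Putting the derivatives on $\eta$, we obtain, for $i=1,2$ and $0\le j\le2$,
\begin{equation}\label{eq:compare}
\big|\sqrt{a_i(x)}-\sqrt{\tilde a_i(0)}\big|\le2B,\qquad \big|\nd^ja_i(x)-\nabla^j\tilde a_i(0)\big|\le CB\big(\sqrt{\tilde a_i(0)}+B\big).
\end{equation}

\textbf{Second step: the function $N$.}
Let $q_\lambda=\min(q,\lambda)$ and
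\[
N=B+q\dd+q_\lambda+(r-1)_+ .
\]
In view of \eqref{eq:coerc} and \eqref{eq:point}, only $q_\lambda$ remains to be estimated. By \eqref{eq:grad},
\[
\frac1\delta\int q_\lambda^2\le\frac1\delta\int qq_\lambda=\frac1\delta\int qq_\lambda(1-|\xi|^2)+\int q_\lambda\,\xi\cdot\nabla r-\frac1\eps\int q_\lambda\,\xi\cdot e .
\]
The first term on the right is $O(\cE)$. The second is $O(\lambda)$ after an integration by parts, because $\int_0^rq_\lambda\le\lambda$. The third is at most $\frac1{2\delta}\int q_\lambda^2+\cE$. Hence $\delta^{-1}\int N^2\le C(\cE+\lambda)$.

\textbf{Third step: points where $B+\lambda\le c_0q$.}
Here $c_0\le1$ is a small constant. At such points, $0<r<1$ and $B+\lambda\le N$. By \eqref{eq:A}, $\sqrt{A_i(z)}\ge cq$. So for $j\le2$, \eqref{eq:compare} shows that $\nd^j(a_i+\lambda^2)$ differs from $A_i^{(j)}(z)\nu^{\otimes j}$ by at most $CA_i(z)(B+\lambda)/q$. Taking logarithms and composing with $\ell_0^{-1}$, we get, for $c_0$ small,
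\[
|Z-z|+|\nd Z-\nu|+|\nd^2Z|\le C\,\frac{B+\lambda}{q}\le1 .
\]
In particular $|z|\le CK$, so $r\mu(z)\le CKq$. By \eqref{eq:mu} and $|\nu-\xi|\le C\dd$,
\[
r\big|\nd\omega-\gamma(z)\xi\big|+r\big|\nd^2\omega-\gamma'(z)\,\xi\otimes\xi\big|\le CK(B+\lambda+q\dd)\le CKN .
\]
This gives the first estimate of the lemma. The coefficients of $\cL$ are $O(r)$, so it also gives
\[
\cL=\tfrac12|\xi|^2\xi\,\big((3q-rq')\gamma(z)+r\gamma'(z)\big)+O(KN).
\]
The second estimate now follows from \eqref{eq:ode}.

\textbf{Fourth step: the other points.}
There, $q\le CN$. It therefore suffices to prove that
\[
r\big(|\nd\omega|+|\nd^2\omega|\big)\le CKN .
\]
By \eqref{eq:omega}, this holds whenever $r\le CN$. That covers the cases $r\le\frac12$ and $r\ge2$, as well as the case $B\ge c_1$, for any fixed $c_1>0$.

Assume now that $\frac12\le r\le2$ and $B\le c_1$. For $c_1$ small, \eqref{eq:compare} gives $a_1\approx1$. Then
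\[
|\nd\ell|+|\nd^2\ell|\le C\Big(|\nd a_1|+|\nd^2a_1|+\frac{a_2}{a_2+\lambda^2}\Big),
\]
and \eqref{eq:omega}, \eqref{eq:muZ} yield
\[
|\nd\omega|+|\nd^2\omega|\le CK\big(|\nd a_1|+|\nd^2a_1|+\sqrt{a_2}\big).
\]
If $r<1$, then \eqref{eq:A} and the bound $|A_1'|+|A_1''|\le C(1-A_1)$ show that
\[
|\nabla\tilde a_1(0)|+|\nabla^2\tilde a_1(0)|+\sqrt{\tilde a_2(0)}\le C(1-r)\le Cq .
\]
If $r\ge1$, the left hand side is zero. By \eqref{eq:compare}, we conclude that $|\nd\omega|+|\nd^2\omega|\le CK(q+B)\le CKN$.
\end{proof}

\begin{lemma}\label{lem:time}
We have $\int_{\cB}\rho\,|\delta D\omega|^2\le CK^2(\cE+\eps^2)$.
\end{lemma}

\begin{proof}
Since $\dv v=0$,
\[
\delta(DM\varphi-MD\varphi)(x)=\int\nabla\eta(y)\cdot\big(v(x+\delta y)-v(x)\big)\varphi(x+\delta y)\,dy .
\]
For $\varphi=\rho$ and for $\varphi=(1-a_1)_+^2$, this is bounded by $C\eps(M\varphi+\lambda^2)$. Indeed, the increment of $v$ is $O(\eps)$ for $|y|\le1/\eps$. The region $|y|>1/\eps$ contributes $O(\eps^3)$, because $\eta$ is exponentially small there, and $\varphi$ is bounded in $L^1$ or in $L^\infty$.

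Now $D\rho=-\dv(rw)$. Set $W_1=M(|w|^2)$ and $W_2=M(\one_{a_1<1}W_1)$. The Cauchy--Schwarz inequality gives, in turn,
\begin{align*}
\delta|Da_1|&\le C\sqrt{a_1W_1}+C\eps(a_1+\lambda^2),\\
\delta|Da_2|&\le C\sqrt{a_2(W_2+\eps^2)}+C\eps(a_2+\lambda^2).
\end{align*}
As $|D\omega|\le C\mu(Z)|D\ell|$, we deduce from \eqref{eq:mu} and \eqref{eq:muZ} that
\[
\rho|\delta D\omega|^2\le C\frac{\rho}{a_1}W_1+CK^2\Big(\rho+\frac{\rho}{a_1}\Big)(W_2+\eps^2).
\]

On any cube of side $\delta$, the function $a_1$ is at least $c$ times the mean of $\rho$. So the mean of $\rho/a_1$ on the cube is at most $C$. It follows that $\int_{\cB}\rho/a_1\le C$ and $M(\rho/a_1)\le C$ (a bound of this type is used in \cite{KMT}). Since $M$ is symmetric,
\[
\int\frac{\rho}{a_1}W_1\le C\int|w|^2,\qquad \int\Big(\rho+\frac\rho{a_1}\Big)W_2\le\int(a_1+C)\one_{a_1<1}W_1\le C\int|w|^2 .
\]
The lemma follows.
\end{proof}

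\begin{proof}[Proof of Proposition~\ref{prop:corr}]
Let $X=\delta\omega\alpha\xi$ and $\cC=\int rw\cdot X$. By \eqref{eq:omega}, $|X|\le C\delta K\le C\eps$ and $|\nabla X|\le C$. Hence $|\cC|\le C\eps$. By \eqref{eq:mom} and Lemma~\ref{lem:time},
\[
\frac{d\cC}{dt}=\cS(X)+O\big(K(\cE+\lambda)\big).
\]
We compute $\cS(X)$, writing $\simeq$ for equality up to $O(K(\cE+\lambda))$. With $\Theta=\alpha\,\xi\cdot\nd\omega$, we have
\begin{gather*}
\nabla X=\alpha\nd\omega\otimes\xi+O(\delta K),\qquad \dv X=\Theta+O(\delta K),\\
\nd\dv X=\alpha(\nd^2\omega)\xi+O(\delta K).
\end{gather*}
By \eqref{eq:apriori} and $\|\eps\nabla r\|_{L^2}\le C$, these remainders contribute $O(\eps K)$ below.

Since $\eps\nabla r=b\xi+e$, the first two terms of $\cS(X)$ are
\[
\int\Big(\eps^2\nabla r\otimes\nabla r:\nabla X+\frac p\delta\dv X\Big)\simeq\int\Big(\frac\Theta\delta(q^2|\xi|^2+p)+b\Theta\,\xi\cdot e+\alpha b|\xi|^2e\cdot\nd\omega\Big).
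\]
The third one equals $\frac12\int r(q\xi+\eps e)\cdot\nabla\dv X$, by \eqref{eq:grad}. We integrate by parts in the term containing $rq\xi$, and we use $\int rq\le C\eps$ and $|(rq)'|\le Cr$. This gives
\[
\frac{\eps^2}{4}\int\nabla\rho\cdot\nabla\dv X\simeq\int\Big(-\frac\Theta2(rq)'\Big(\frac{q|\xi|^2}{\delta}+\frac{\xi\cdot e}{\eps}\Big)+\frac{\alpha r}{2\eps}\,e\cdot(\nd^2\omega)\xi\Big).
\]
For $r<1$, we have $p=\frac12q(rq'-q)=\frac12(rq)'q-q^2$. Adding up,
\[
\cS(X)\simeq\frac1\delta\int_{r<1}p\,\Theta\,(1-|\xi|^2)+\frac1\delta\int_{r\ge1}p\,\Theta+\frac1\eps\int\alpha\,e\cdot\cL .
\]
We now apply Lemma~\ref{lem:space}. For $r<1$ we have $|p|\le Crq$, so the first integrand is at most $CKq\dd^2(q+N)\le CKN^2$. By \eqref{eq:point}, the second one is at most $CF+CK\sqrt FN$. So the first two terms are $O(K(\cE+\lambda))$. Finally,
\[
\frac1\eps\int\alpha\,e\cdot\cL\simeq-\int\alpha\,b|\xi|^2\,\xi\cdot e\simeq-\int\alpha\,b\,\xi\cdot e ,
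\]
where the last step uses \eqref{eq:coerc}.
\end{proof}

\section{Convergence to the capillary flow}\label{sec:conv}

It remains to control $\cD$. We introduce the weak norm
\[
\cN=\sup\Big\{\int(\rho-\chi)\varphi\ :\ \|\varphi\|_{W^{1,\infty}}\le1\Big\}\le C(\sqrt{\cD}+\eps).
\]
Apply \eqref{eq:mass} to a function $\varphi$ with $D\varphi=0$, for which $\int\chi\varphi$ is constant. We obtain
\begin{equation}\label{eq:weak}
\cN(t)^2\le C\cN(t_0)^2+C\int_{t_0}^t\cE,\qquad 0\le t_0\le t\le T.
\end{equation}

If the interface were a graph over $\Gamma_t$, then $\cD$ and $\cE$ would control the squares of the $L^2$ and $H^1$ norms of its height. The next lemma is the corresponding interpolation inequality, without any graph assumption. Column averages are also used as heights in \cite{FH}.

\begin{lemma}\label{lem:interp}
For every $\kappa>0$, there exists $C_\kappa$ such that on $[0,T]$,
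\[
\cD\le\kappa\,\cE+C_\kappa\big(\cN^2+(\cE+\cD)^{\frac n{n-1}}+\eps^2\big).
\]
\end{lemma}

\begin{proof}
\textbf{First step: far from $\Gamma_t$.}
Let $O=\{|s|>s_0/2\}$, $G=|\zeta-\chi|$, and $\cV=\int_OG\le C\cD$. By \eqref{eq:grad} and \eqref{eq:coerc}, $\int_O|\nabla G|\le C\cE$. Moreover,
\[
G=G^2+\zeta(1-\zeta)\le G^{\frac n{n-1}}+\zeta(1-\zeta).
\]
The embedding $W^{1,1}(O)\subset L^{n/(n-1)}(O)$ and \eqref{eq:apriori} give
\begin{equation}\label{eq:far}
\cV\le C(\cE+\cD)^{\frac n{n-1}}+C\eps^2 .
\end{equation}

\textbf{Second step: heights.}
Near $\Gamma_t$, use the coordinates $x=y+z\nabla s(y)$, with $y\in\Gamma_t$ and $|z|<s_0$. Set
\[
H_0=\int_{-s_0}^{s_0}(\chi-\zeta)\,dz,\qquad H_1=\int_{-s_0}^{s_0}z(\chi-\zeta)\,dz,\qquad m=\int_{-s_0}^{s_0}\zeta(1-\zeta)\,dz .
\]
Since $z(\chi-\zeta)=|z|G$, we have $H_1\ge0$ and $\cD\le C\int_{\Gamma_t}H_1+\cV$. The field $\xi$ is normal to the level sets of $s$, and $|\xi|\ge\frac12$ for $|z|<s_0$. So \eqref{eq:grad} gives $|\nabla_y\zeta|\le Cb|e|$ and $(\partial_z\zeta)_-\le C|e|^2$. In particular,
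\begin{equation}\label{eq:heights}
\int_{\Gamma_t}|\nabla H_0|\le C\sqrt{\cE},\qquad \int_{\Gamma_t}|\nabla H_1|\le C\int\dd\,b|e|\le C\cE .
\end{equation}

For almost every $y$, the function $\zeta(y,\cdot)$ is absolutely continuous. Call $y$ regular if $\int(\partial_z\zeta)_-\,dz\le\frac14$ and $\zeta(y,z_*)=\frac12$ for some $z_*\in(-s_0,s_0)$. If $\zeta(y,\cdot)$ omits the value $\frac12$, then $G\ge\frac12$ on one of the two intervals $s_0/2<\pm z<s_0$. Hence the points which are not regular have measure $O(\cE+\cV)$.

At a regular point, $\zeta\le\frac34$ for $z<z_*$ and $\zeta\ge\frac14$ for $z>z_*$, so that $|\zeta-\one_{z>z_*}|\le4\zeta(1-\zeta)$. Thus $|H_0-z_*|\le4m$ and $H_1\le z_*^2+4m$. Since $\int_{\Gamma_t}m\le C\eps^2$, we infer
\begin{equation}\label{eq:sqrt}
\int_{\Gamma_t}\sqrt{H_1}\le\int_{\Gamma_t}|H_0|+C(\cE+\cV+\eps).
\end{equation}

\textbf{Third step: interpolation.}
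Bounded sets of $W^{1,1}(\Gamma_t)$ are relatively compact in $L^1(\Gamma_t)$. By the usual contradiction argument, for all $\kappa_0,\kappa_1>0$ and all $H\in W^{1,1}(\Gamma_t)$,
\begin{align*}
\|H\|_{L^1}&\le\kappa_1\|\nabla H\|_{L^1}+C_{\kappa_1}\Big(\int_{\Gamma_t}\sqrt{|H|}\Big)^2,\\
\|H\|_{L^1}&\le\kappa_0\|\nabla H\|_{L^1}+C_{\kappa_0}\|H\|_{(W^{1,\infty})'} .
\end{align*}
Pulling back to $\Gamma_0$ shows that the constants are uniform in $t$.

Given $\varphi\in W^{1,\infty}(\Gamma_t)$, we test $\rho-\chi$ against $\varphi(y)$, divided by the Jacobian of the coordinates and multiplied by a cutoff in $z$ which equals $1$ for $|z|\le s_0/2$. This shows that $\|H_0\|_{(W^{1,\infty})'}\le C(\cN+\eps+\cV)$. Apply the first inequality to $H_1$ and the second one to $H_0$. With \eqref{eq:heights} and \eqref{eq:sqrt}, we get
\[
\cD\le C\kappa_1\cE+C_{\kappa_1}\big(\kappa_0^2\,\cE+C_{\kappa_0}(\cN+\eps+\cE+\cV)^2\big)+\cV .
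\]
Choose $\kappa_1$ small, then $\kappa_0$ small, and use \eqref{eq:far} and the boundedness of $\cE$ and $\cD$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:cap}]
Let $Y=\cE+\cD+\eps$ and $0\le t_0\le t\le T$. We integrate $\frac{d}{dt}(\cH-\cC)$, using Lemma~\ref{lem:H} and Proposition~\ref{prop:corr}. For every $\lambda\in[\eps,\frac12]$, this gives
\[
\cE(t)\le C_0\cD(t)+CY(t_0)+CK\int_{t_0}^t(Y+\lambda),
\]
where $C_0$ does not depend on $\lambda$. We apply Lemma~\ref{lem:interp} with $\kappa=1/(2C_0)$, together with \eqref{eq:weak}:
\[
Y(t)\le C_1\Big(Y(t_0)+Y(t)^{\frac n{n-1}}+K\int_{t_0}^t(Y+\lambda)\Big).
\]

The logarithmic factor $K$ is handled as in Yudovich's uniqueness argument. Fix $y_*\in(0,\frac12]$ with $C_1y_*^{1/(n-1)}\le\frac12$. Assume that $Y(t_0)<y_*$, and take $\lambda=Y(t_0)$. As long as $Y\le y_*$, the superlinear term can be absorbed. Gronwall's lemma then gives, for some $C_2\ge1$,
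\[
Y(t)\le C_2\lambda\,e^{C_2K(t-t_0)}=C_2Y(t_0)^{1-C_2(t-t_0)} .
\]
By continuity, if $C_2\sqrt{Y(t_0)}<y_*$, then $Y(t)\le C_2\sqrt{Y(t_0)}$ for $0\le t-t_0\le1/(2C_2)$. We iterate this $j=\lceil2C_2T\rceil$ times. If $Y(0)$ is small enough, we obtain
\[
\sup_{[0,T]}Y\le C_2^2\,Y(0)^{2^{-j}} .
\]

Since $\int_{\Omega_0}\dv\xi=-|\Gamma_0|$, it follows from \eqref{eq:K} and \eqref{eq:apriori} that $Y(0)\le C(\iota+\eps)$. Finally, \eqref{eq:apriori} and the identity $J-\chi v=rw+(\rho-\chi)v$ bound the quantity in the theorem by $C\sup\sqrt Y$. This proves the theorem with $\beta=2^{-j-1}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:energy}]
We have shown that $Y\to0$ uniformly on $[0,T]$. The first claim follows from $\Lambda-\chi v=w+(r-\chi)v$ and $|r-\chi|^2\le|\rho-\chi|$.

By the computation leading to \eqref{eq:coerc}, the function $\frac{\eps^2}{2}|\nabla r|^2+F/\delta$ differs from $\sigma\xi\cdot\nabla\zeta$ by at most $\cE$ in $L^1$. Moreover,
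\[
\int\varphi\,\xi\cdot\nabla\zeta=-\int\zeta\dv(\varphi\xi)\longrightarrow-\int_{\Omega_t}\dv(\varphi\xi)=\int_{\Gamma_t}\varphi .\qedhere
\]
\end{proof}

\section{Construction of initial data}

\begin{proof}[Proof of Proposition~\ref{prop:data}]
Let $v_0=v(0)$. Let $A\in C_c^\infty(\R^n)$ be real and equal to $\sqrt{\bar\rho(0)}$ in $\Omega_0$. If $\delta=\eps^2$, take $A=1$ near $\overline{\Omega_0}$. Set
\[
a_0^\eps(x)=A(x)\,R\Big(\frac{s(0,x)}{\eps\sqrt\delta}\Big).
\]
We use the coarea formula, the exponential convergence of $R$, and the identities $R'^2=2F(R^2)$ and $\int R'^2=\sigma$. In both scalings, they give $\|(a_0^\eps)^2-\bar\rho(0)\|_{L^1}=O(\eps)$ and
\[
\int\Big(\frac{\eps^2}{2}|\nabla a_0^\eps|^2+\frac1\delta F\big((a_0^\eps)^2\big)+(a_0^\eps)^2\Big(\frac{|v_0|^2}{2}+V\Big)\Big)=E_0+O(\eps).
\]
When $v_0=\nabla\phi_0$ in $\Omega_0$, we extend $\phi_0$ smoothly and replace $v_0$ by $\nabla\phi_0$ above. This proves the second statement.

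In general, the vorticity has to be carried by many quantized vortices, as in \cite{Se}. We let a random function place them. Let $\psi\in C_c^\infty(\R^n)$ be real, with $\sum_{j\in\mathbb Z^n}\psi(\cdot-j)^2=1$. Let $g_j$ be independent standard complex Gaussian variables, and set
\[
G(x)=\sum_jg_j\,\psi\Big(\frac{x}{\sqrt\eps}-j\Big)e^{iv_0(\sqrt\eps j)\cdot x/\eps},\qquad U=\frac{G}{\max(|G|,\eps^2)} .
\]
For each $x$, the variable $G(x)$ is a standard complex Gaussian, and $(\eps\nabla-iv_0)G(x)$ is a centered Gaussian vector of variance $O(\eps)$. The map $G\mapsto U$ commutes with the rotations of the complex plane, so
\[
|(\eps\nabla-iv_0)U|\le\frac{|(\eps\nabla-iv_0)G|}{\max(|G|,\eps^2)} .
\]
H\"older's inequality with exponents $12$ and $12/11$ gives $\mathbb E|(\eps\nabla-iv_0)U|^2\le C\eps^{2/3}$. Also, $\mathbb P(|U(x)|<1)\le\eps^4$. By Markov's inequality, there is a realization such that, on the support of $A$,
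\[
\|(\eps\nabla-iv_0)U\|_{L^2}\le C\eps^{1/3},\qquad \big|\{|U|<1\}\big|\le C\eps^4 .
\]
Take $u_0^\eps=a_0^\eps U$. Then $\eps\nabla u_0^\eps=(\eps\nabla a_0^\eps+iv_0a_0^\eps)U+O_{L^2}(\eps^{1/3})$. On the set $\{|U|<1\}$, both $\eps^2|\nabla a_0^\eps|^2$ and the potential energy density are $O(\eps^{-2})$, so this set contributes $O(\eps^2)$. Hence $\iota^\eps=O(\eps^{1/3})$.
\end{proof}

\end{document}
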